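\documentclass[11pt]{article}
\usepackage{amsmath,amsthm,amssymb}
\usepackage[margin=1.1in]{geometry}
\usepackage{parskip}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{pro}[thm]{Proposition}
\newtheorem{thml}{Theorem}
\renewcommand{\thethml}{\Alph{thml}}
\renewcommand{\labelenumi}{\upshape(\roman{enumi})}

\newcommand{\Irr}{\operatorname{Irr}}
\newcommand{\Aut}{\operatorname{Aut}}
\newcommand{\Out}{\operatorname{Out}}
\newcommand{\Br}{\operatorname{Br}}
\newcommand{\bl}{\operatorname{bl}}
\newcommand{\SL}{\operatorname{SL}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\bG}{\mathbf{G}}
\newcommand{\bC}{\mathbf{C}}
\newcommand{\bJ}{\mathbf{J}}
\newcommand{\bK}{\mathbf{K}}
\newcommand{\bM}{\mathbf{M}}
\newcommand{\bT}{\mathbf{T}}
\newcommand{\fS}{\mathfrak{S}}
\newcommand{\fA}{\mathfrak{A}}

\title{\bf Equal height zero degrees and nilpotent $2$-blocks}
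\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Malle and Navarro conjectured that a $p$-block of a finite group is nilpotent exactly when its irreducible characters of height zero all have the same degree. We prove this conjecture for $p=2$ and all finite groups. In particular, nilpotent $2$-blocks can be recognised from the character table.
\end{abstract}

\section*{Introduction}

Nilpotent blocks were introduced by Brou\'e and Puig \cite{BP}. They are defined locally: a $p$-block $B$ of a finite group $G$ is nilpotent if $N_G(Q,e)/C_G(Q)$ is a $p$-group for every $B$-Brauer pair $(Q,e)$. The Malle--Navarro Conjecture \cite{MN} predicts a global description, namely
\[B\text{ is nilpotent}\iff |\{\chi(1)\mid \chi\in\Irr_0(B)\}|=1,\]
where $\Irr_0(B)$ is the set of height zero characters of $B$. The implication from left to right is proved in \cite{BP}.

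For principal blocks, the converse is a theorem of Isaacs and Smith \cite{IS}. For abelian defect groups, it follows from work of Okuyama and Tsushima \cite{OT} and the height zero theorem of Kessar and Malle \cite{KM13}. Malle and Navarro verified it for quasi-simple groups, apart from spin blocks, later settled by Gramain \cite{Gr}, and quasi-isolated blocks of exceptional groups at bad primes. For $p$-solvable groups they were led to a question on large orbits. Kessar, Linckelmann and Navarro \cite{KLN} characterised nilpotent blocks by the sum of the squares of the height zero degrees, but their criterion also involves the focal subgroup. We know of no published proof of the conjecture for any prime, even for solvable groups.

Our main theorem settles the conjecture for the prime $2$.

\begin{thml}\label{A}
Let $B$ be a $2$-block of a finite group. Then $B$ is nilpotent if and only if all characters in $\Irr_0(B)$ have the same degree.
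\end{thml}

Thus the character table determines which $2$-blocks are nilpotent, which was the motivation for the conjecture. Odd primes are not treated here.

The guiding idea comes from the work of Mart\'inez and Rossi \cite{MR} on degree divisibility in $p$-solvable groups. They reach the normaliser of a $p$-subgroup through Fong--Reynolds reduction, Clifford theory over linear characters of $O_p(G)$ and an isomorphism of character triples, and they record the factor by which degrees change at each step. We use this scheme to pass equality of degrees to a proper local subgroup. Since our groups need not be solvable, the Glauberman correspondence is replaced in one place by the Brauer homomorphism, and in another by the bijections of Navarro--Sp\"ath \cite{NS} and Ruhstorfer \cite{Ru}.

When the group has components, we also need to know that certain degrees cannot be made equal by Clifford theory. Our second theorem provides a divisibility obstruction. The \emph{stable} characters in its statement are height zero characters that extend along a Sylow $2$-subgroup of the automorphism group of the block. The precise definition is in Section \ref{s1}.

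\begin{thml}\label{B}
Let $L$ be quasi-simple, let $S=L/Z(L)$, and let $b$ be a $2$-block of $L$ lying over a faithful character of $O_{2'}(Z(L))$. Let $\bar b$ be the block of $\bar L=L/O_2(Z(L))$ dominated by $b$. Then one of the following holds.
\begin{enumerate}
\item $L$ is normal in a finite group $\tilde L$ with $Z(L)\le Z(\tilde L)$, and $b$ is covered by a block of $\tilde L$ whose irreducible characters all have the same degree.
\item $\bar b$ has stable characters $\vartheta_1,\vartheta_2$ such that $\vartheta_2(1)$ does not divide $\vartheta_1(1)|\Out(S)|$.
\end{enumerate}
\end{thml}

The proof uses the classification of finite simple groups and the known description of their $2$-blocks.

Section \ref{s1} contains the tools for comparing degrees. In Section \ref{s2} we deduce Theorem \ref{A} from Theorem \ref{B} by studying a minimal counterexample. Theorem \ref{B} is proved in Section \ref{s3}.

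\section{Preliminary results}\label{s1}

All blocks are $2$-blocks. We follow \cite{Isa} and \cite{N98} for characters and \cite{AKO} for fusion systems. We fix a large enough $2$-modular system with valuation ring $\mathcal O$ and algebraically closed residue field $k$. When convenient, we identify a block with its idempotent over $k$. The restriction of $\chi$ to elements of odd order is $\chi^0$.

As in \cite{MN}, a block is \emph{EHZD} if its height zero characters have equal degrees. It has \emph{a single degree} if all its irreducible characters do. We begin with known facts.

\begin{thm}\label{nil}
Let $B$ be a block of $G$ with defect group $D$.
\begin{enumerate}
\item If $B$ is nilpotent, then it has a unique irreducible Brauer character $\varphi$, its Cartan invariant is $|D|$, and $\chi^0=\varphi$ for all $\chi\in\Irr_0(B)$ \cite{BP}.
\item $B$ has a single degree if and only if $B$ is nilpotent and $D$ is abelian \cite{OT}.
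\item Suppose that $B$ covers a $G$-invariant nilpotent block of $N\unlhd G$ with defect group $Q$. Then there is a finite group $G_0$, having a central subgroup of odd order and of index $|G:N||Q|$, such that the $\mathcal O$-algebra $B$ is a full matrix algebra over a block $B_0$ of $G_0$ \cite{KP}, \cite[Corollary 3.15]{PZ}. If $B_0$ is nilpotent, then so is $B$ \cite[Theorem 8.2]{Pu}.
\item Let $Q\unlhd D$, and let $B'$ be a block of $N_G(Q)$ with defect group $D$ that induces $B$. If $B$ is nilpotent, then so is $B'$. The converse holds if $Q$ is abelian and $Q=D\cap N$ for some $N\unlhd G$.
\end{enumerate}
\end{thm}

For (iv), note that $B$ has a fusion system $\cF$ on $D$ such that $N_\cF(Q)$ is a fusion system of $B'$ \cite[IV.3.19]{AKO}. Under the last hypothesis $Q$ is abelian and strongly closed, so $N_\cF(Q)=\cF$ \cite[I.4.7]{AKO}.

\begin{thm}[{Murai \cite[Lemma 2.2, Theorem 4.4]{Mu}}]\label{murai}
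Let $N\unlhd G$, let $B$ be a block of $G$ covering the block $b$ of $N$, and let $\xi\in\Irr(b)$. Then $\xi$ lies under a member of $\Irr_0(B)$ if and only if $\xi$ has height zero and extends to $ND$ for some defect group $D$ of the Fong--Reynolds correspondent of $B$ over $b$.
\end{thm}

The next result plays the role of \cite[Proposition 1.1]{MR}.

\begin{pro}\label{AM}
Let $b$ be a block of $N$ with defect group $Q$ and Brauer correspondent $b'$. There is a bijection $\vartheta\mapsto\vartheta'$ from $\Irr_0(b)$ to $\Irr_0(b')$ with the following property. Let $N\unlhd X$ with $b$ invariant in $X$, let $B$ be a block of $X$ covering $b$, and let $B'$ be its Harris--Kn\"orr correspondent in $N_X(Q)$. Then for each $\vartheta$ there is a height preserving bijection $\chi\mapsto\chi'$ from $\Irr(B\mid\vartheta)$ to $\Irr(B'\mid\vartheta')$ such that
\[\chi(1)/\chi'(1)=\vartheta(1)/\vartheta'(1).\]
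\end{pro}

\begin{proof}
All non-abelian simple groups satisfy the inductive Alperin--McKay condition at $2$ \cite{Ru}. Hence \cite[Theorem 7.1]{NS}, applied to $N\unlhd N\rtimes\Aut(N)_b$, gives an $\Aut(N)_{b,Q}$-equivariant bijection whose character triples are block isomorphic. By the butterfly theorem \cite[Theorem 4.6]{Sp18}, the triples $(X_\vartheta,N,\vartheta)$ and $(N_X(Q)_{\vartheta'},N_N(Q),\vartheta')$ are block isomorphic for every $X$ as above. This yields a bijection $\psi\mapsto\psi'$ above $\vartheta$ and $\vartheta'$ with $\psi(1)/\vartheta(1)=\psi'(1)/\vartheta'(1)$ and $\bl(\psi')^{X_\vartheta}=\bl(\psi)$.

Compose it with the Clifford correspondences. Since $X=NN_X(Q)$, the two inertia groups have the same index, and the degree formula follows. Blocks are matched by transitivity of block induction. Finally, $\vartheta(1)_2/\vartheta'(1)_2=|X:N_X(Q)|_2$, and $B$ and $B'$ have the same defect. So heights are preserved.
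\end{proof}

\begin{pro}\label{transfer}
Let $N\unlhd G$, and let $B$ be an EHZD block of $G$ covering a $G$-invariant block $b$ with defect group $Q$. Suppose that $N$ is also normal in a group $\tilde N$, and that $b$ is covered by a block $\tilde b$ of $\tilde N$ with a single degree. Then the Harris--Kn\"orr correspondent $B'$ of $B$ in $N_G(Q)$ is EHZD. If $B'$ is nilpotent, then so is $B$.
\end{pro}

\begin{proof}
By Fong--Reynolds we may assume that $b$ is $\tilde N$-invariant. By Theorem \ref{nil}(ii) and (iv), the group $Q$ is abelian and the Harris--Kn\"orr correspondent of $\tilde b$ has a single degree. Proposition \ref{AM} with $X=\tilde N$ now shows that $\vartheta(1)/\vartheta'(1)$ is independent of $\vartheta\in\Irr_0(b)$. Every member of $\Irr_0(B')$ lies over some $\vartheta'$ by Theorem \ref{murai}. So Proposition \ref{AM} with $X=G$ shows that $B'$ is EHZD. The last claim is Theorem \ref{nil}(iv).
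\end{proof}

We now define stable characters. Let $N$ be a perfect group whose centre has odd order. For a $2$-subgroup $T$ of $\Aut(N)$, put
\[N\cdot T=(N\rtimes T)/O_2(C_{N\rtimes T}(N)).\]
This group contains $N$ as a normal subgroup of $2$-power index, and the centraliser of $N$ in it is $Z(N)$. If $b$ is a block of $N$, we call $\vartheta\in\Irr_0(b)$ \textbf{stable} if it extends to $N\cdot T$ for some Sylow $2$-subgroup $T$ of $\Aut(N)_b$.

\begin{lem}\label{stable}
Let $N$ and $b$ be as above.
\begin{enumerate}
\item Suppose that $N\unlhd A=NT_0$, where $T_0$ is a $2$-group with image $T$ in $\Aut(N)$. Then there is an isomorphism $A/O_2(C_A(N))\cong N\cdot T$ that is the identity on $N$.
\item Let $\vartheta$ be stable and let $T\le\Aut(N)_b$ be a $2$-group. Then $T$ fixes some $\Aut(N)_b$-conjugate of $\vartheta$, and every such conjugate fixed by $T$ extends to $N\cdot T$.
\item A character in $b$ of odd degree that is fixed by a Sylow $2$-subgroup of $\Aut(N)_b$ is stable.
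\end{enumerate}
\end{lem}

\begin{proof}
We have $C_A(N)=Z(N)\times O_2(C_A(N))$. The natural maps from $N\rtimes T_0$ onto $A$ and onto $N\rtimes T$ have kernels that are $2$-groups centralising $N$. So both groups in (i) are the quotient of $N\rtimes T_0$ by $O_2(C_{N\rtimes T_0}(N))$. Part (ii) follows from (i) and Sylow's theorem in $\Aut(N)_b$ and in the stabiliser of the character. Part (iii) is \cite[Corollary 8.16]{Isa}, since $N$ is perfect.
\end{proof}

\begin{pro}\label{divide}
Let $N\unlhd G$ be perfect with centre of odd order, and put $C=C_G(N)$. Let $B$ be an EHZD block of $G$ covering a $G$-invariant block $b$ of $N$. If $\Theta_1,\Theta_2\in\Irr_0(b)$ are stable, then $\Theta_2(1)$ divides $\Theta_1(1)|G:NC|$.
\end{pro}

\begin{proof}
We may replace each $\Theta_i$ by an $\Aut(N)_b$-conjugate. By Lemma \ref{stable} and Theorem \ref{murai}, we may therefore assume that $\Theta_2$ lies under some $\chi_2\in\Irr_0(B)$. Choose a constituent of $\chi_2$ on the central product $NC$ lying over $\Theta_2$, and write it as $\Theta_2\cdot\gamma$ with $\gamma\in\Irr(C)$. By Theorem \ref{murai}, it has height zero and extends to a character $\xi$ of $X=NCD$, where $D$ is a defect group of the Fong--Reynolds correspondent of $B$ over $\bl(\Theta_2\cdot\gamma)$.

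Let $T$ be the image of $D$ in $\Aut(N)$, and put $A=N\cdot T$. By Lemma \ref{stable}, after conjugating $\Theta_1$, both $\Theta_i$ have extensions $\hat\Theta_i$ to $A$. Let $\Gamma\le X\times A$ consist of the pairs whose entries induce the same automorphism of $N$. It maps onto $A$, it maps onto $X$ with kernel $1\times Z(N)$, and it contains $N$ diagonally as a normal subgroup. Inflate $\xi$ and the $\hat\Theta_i$ to $\Gamma$. By Gallagher's theorem, $\xi=\hat\Theta_2\rho$ for some $\rho\in\Irr(\Gamma/N)$.

The $\Theta_i$ lie over the same character of $Z(N)$, so $\hat\Theta_1\rho$ is also trivial on $1\times Z(N)$. It is therefore a character of $X$. Since the $\hat\Theta_i$ are trivial on $C\times1$, it extends $\Theta_1\cdot\gamma$.

Now $\Theta_1\cdot\gamma$ has height zero and lies in the block of $\Theta_2\cdot\gamma$. By Theorem \ref{murai} it lies under some $\chi_1\in\Irr_0(B)$. Then $\Theta_2(1)\gamma(1)$ divides $\chi_2(1)=\chi_1(1)$, which divides $\Theta_1(1)\gamma(1)|G:NC|$ by \cite[Corollary 11.29]{Isa}.
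\end{proof}

Our last tool carries irreducible induction to local subgroups. If $U\le H$, we say that a block $e$ of $U$ is \textbf{separated in $H$} if $ehe=0$ for all $h\in H\setminus U$.

\begin{lem}\label{sep}
Let $e$ be a block of $U\le H$.
\begin{enumerate}
\item If $e$ is separated in $H$, then every simple $kUe$-module induces to a simple $kH$-module.
\item Suppose that $e$ is nilpotent, and that its simple module induces to a simple module in a nilpotent block of the same defect. Then $e$ is separated in $H$.
\item Let $Q$ be a $2$-subgroup of $U$ and $f$ a block of $N_U(Q)$ with $f^U=e$. If $e$ is separated in $H$, then $f$ is separated in $N_H(Q)$.
\end{enumerate}
\end{lem}

\begin{proof}
(i) Let $W$ be a simple $kUe$-module. The idempotents $heh^{-1}$, for $hU\in H/U$, are orthogonal, so they are the projections of $W^H$ onto the summands $h\otimes W$. A non-zero submodule therefore meets $1\otimes W$. Hence it contains $1\otimes W$ and equals $W^H$.

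(ii) Let $m$ be the dimension of the simple $kUe$-module $W$, and let $2^a$ be the order of the defect groups. By Theorem \ref{nil}(i), $kUe$ has dimension $m^22^a$ and composition length $m2^a$. So the projective module $kHe$ has $m2^a$ composition factors, all isomorphic to $W^H$. The projective cover of $W^H$ has length $2^a$, so $kHe$ is the sum of $m$ copies of it. Thus $\dim ekHe=m^22^a$, and $ekHe=kUe$. For $h\notin U$, the element $ehe$ is supported on $UhU$, and hence is zero.

(iii) Let $y\in N_H(Q)\setminus U$. Applying the Brauer homomorphism to $e\cdot yey^{-1}=0$ gives $\Br_Q(e)\cdot y\Br_Q(e)y^{-1}=0$. Since $f=f\Br_Q(e)=\Br_Q(e)f$, we obtain $fyf=0$.
\end{proof}

\section{Proof of Theorem \ref{A}}\label{s2}

In this section we assume Theorem \ref{B}. Let $B$ be an EHZD block of $G$ that is not nilpotent, and put $Z=O_{2'}(Z(G))$. Choose $G$ first with $|G:Z|$ minimal and then with $|G|$ minimal. Let $\lambda\in\Irr(Z)$ lie under $B$. It is faithful, since otherwise we could factor out its kernel.

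\begin{lem}\label{reduce}
Let $b$ be a block of $N\unlhd G$ covered by $B$. Then $b$ is $G$-invariant. If $b$ is nilpotent, then $N\le O_2(G)\times Z$. In particular, $O_{2'}(G)=Z$.
\end{lem}

\begin{proof}
The Fong--Reynolds correspondence preserves heights and fusion systems, and it multiplies all degrees by the same number. As $Z\le G_b$, minimality gives $G_b=G$.

Suppose that $b$ is nilpotent. We may replace $N$ by $NZ$. Let $Q$ be a defect group of $b$. The block $B_0$ of Theorem \ref{nil}(iii) has degrees proportional to those of $B$, so it is EHZD, and it is not nilpotent. Hence $|G:N||Q|\ge|G:Z|$, which forces $N=Q\times Z$.
\end{proof}

\begin{lem}\label{nocomp}
The group $G$ has no components.
\end{lem}

\begin{proof}
Let $L$ be a component and $S=L/Z(L)$. Let $N$ be the product of the $t$ conjugates of $L$, and let $b$ and $b_1$ be the blocks of $N$ and $L$ under $B$. Since $b$ is invariant, conjugation identifies each conjugate of $L$, together with its block, with $(L,b_1)$. As $O_{2'}(Z(L))\le Z$, Theorem \ref{B} applies to $b_1$.

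Suppose that Theorem \ref{B}(i) holds. Write $N=L^t/Y$ with $Y\le Z(L)^t$. Then $b$ is covered by a block of $\tilde L^t/Y$ with a single degree. By Lemma \ref{reduce}, $b$ is not nilpotent, so its defect group $Q$ is not central in $N$. Hence $Z\le N_G(Q)<G$. Proposition \ref{transfer} and minimality show that $B$ is nilpotent, a contradiction.

So Theorem \ref{B}(ii) holds. Use bars for images in $G/O_2(Z(N))$. By \cite[Theorem 9.9]{N98}, $B$ dominates a block $\bar B$ of $\bar G$ whose defect groups are the images of those of $B$. Then $\Irr_0(\bar B)\subseteq\Irr_0(B)$, so $\bar B$ is EHZD. It covers the block $\bar b$ of $\bar N$ dominated by $b$.

As $\lambda$ is faithful, $\bar N$ is the quotient of $\bar L^t$ by the kernel of $\lambda\times\dots\times\lambda$ on $Z(\bar L)^t$. Therefore
\[\Aut(\bar N)_{\bar b}=\Aut(\bar L)_{\bar b_1}\wr\fS_t.\]
If $\vartheta_i$ extends to $\bar L\cdot T$, then $\Theta_i=\vartheta_i\times\dots\times\vartheta_i$ extends to $(\bar L\cdot T)\wr\fS_t$. By Lemma \ref{stable}(i), the $\Theta_i$ are stable characters of $\bar b$. Proposition \ref{divide} now shows that
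\[\vartheta_2(1)^t\quad\text{divides}\quad\vartheta_1(1)^t\,|\Out(S)|^t\,t!.\]
Some prime $r$ divides $\vartheta_2(1)$ to a higher power than it divides $\vartheta_1(1)|\Out(S)|$. Then $r^t$ divides $t!$, which is impossible.
\end{proof}

Put $R=O_2(G)$. The two lemmas give $F^*(G)=R\times Z$, and so $C_G(R)\le R\times Z$. We use the following standard fact.

\begin{itemize}
\item[$(*)$] Let $X$ be a group with $Z\le Z(X)$ and with a normal $2$-subgroup $R_0$ such that $C_X(R_0)\le R_0\times Z$. Then $X$ has a unique block over $\lambda$. This block has maximal defect, and it is nilpotent only if $X/Z$ is a $2$-group.
\end{itemize}

Indeed, block idempotents of $X$ are supported on elements of odd order in $C_X(R_0)$, and $X$ fixes the unique Brauer pair at $R_0$ over $\lambda$.

Thus $\Irr_0(B)$ is the set of all odd degree characters of $G$ over $\lambda$. Let $d$ be their common degree, and let $P$ be a Sylow $2$-subgroup of $G$. Since $B$ is not nilpotent, $G\ne P\times Z$, and hence $R>1$. Put $H=G/R$ and $\bar P=P/R$, and identify $Z$ with its image in $H$. We call a block of a subgroup of $H$ containing $\bar PZ$ \emph{relevant} if it has maximal defect and lies over $\lambda$.

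Let $\Lambda$ be the set of linear characters of $R$ that extend to $P$. By \cite[Theorem 6.26]{Isa}, each $v\in\Lambda$ has an extension $\hat v$ to $G_v$ of $2$-power order. Suppose that $PZ\le X\le G$. An odd degree character of $X$ has a linear constituent on $P$. So, by the theorems of Clifford and Gallagher, the odd degree irreducible characters of $X$ over $\lambda$ are exactly
\begin{equation}\label{param}
(\hat v\psi)^X,\qquad v\in\Lambda,\quad\psi\in\Irr(X_v/R\mid\lambda)\text{ of odd degree.}
\end{equation}
This is the description used in \cite[Section 2]{MR}.

\begin{lem}\label{rel}
For $v\in\Lambda$, every relevant block of $H_v$ is nilpotent and separated in $H$.
\end{lem}

\begin{proof}
By \eqref{param}, every odd degree character in $\Irr(H_v\mid\lambda)$ has degree $d/|H:H_v|$. So a relevant block $e$ of $H_v$ is EHZD. It is nilpotent by minimality, because $R>1$.

Let $\psi\in\Irr_0(e)$. Then $\psi^H$ has odd degree $d$, so it has a constituent of odd degree. That constituent lies over $\lambda$, and hence has degree $d$. Thus $\psi^H$ is irreducible. Its block is relevant, so it is nilpotent by the case $v=1_R$. By Theorem \ref{nil}(i), both $\psi^0$ and $(\psi^0)^H$ are irreducible. Lemma \ref{sep}(ii) now applies.
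\end{proof}

\begin{lem}\label{local}
Let $Q\unlhd\bar P$ and $X/R=N_H(Q)$. Then the relevant blocks of $N_H(Q)$ are nilpotent, and $\chi^0$ is irreducible for every $\chi\in\Irr(X\mid\lambda)$ of odd degree.
\end{lem}

\begin{proof}
Let $v\in\Lambda$, and let $f$ be a relevant block of $X_v/R=N_{H_v}(Q)$. It induces a relevant block of $H_v$. By Lemma \ref{rel}, Theorem \ref{nil}(iv) and Lemma \ref{sep}(iii), the block $f$ is nilpotent and separated in $N_H(Q)$. Taking $v=1_R$ gives the first claim. If $\chi=(\hat v\psi)^X$ is as in \eqref{param}, then $\psi$ is a height zero character of such a block $f$. So $\psi^0$ is irreducible, and $\chi^0=(\psi^0)^X$ is irreducible by Lemma \ref{sep}(i).
\end{proof}

\begin{lem}\label{self}
We have $N_G(P)=P\times Z$. Moreover, $C_H(z)=\bar P\times Z$ for every involution $z\in Z(\bar P)$.
\end{lem}

\begin{proof}
Put $X=N_G(P)$. An element of odd order in $X$ that centralises $P/P'$ centralises $P$, and so lies in $Z$. By $(*)$, the group $X/P'$ has a unique block over $\lambda$. All its characters have odd degree by It\^o's theorem, so they restrict to irreducible Brauer characters by Lemma \ref{local}. The decomposition matrix of a block is indecomposable, so these restrictions coincide. The block therefore has a single degree and is nilpotent. By $(*)$, we get $X=P\times Z$.

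Now put $X/R=C_H(z)$. The normaliser of $\bar P$ in $C_H(z)$ is $\bar P\times Z$. By Brauer's first main theorem, $C_H(z)$ has only one relevant block. By Lemma \ref{local} this block is nilpotent, so it has a unique irreducible Brauer character $\varphi$.

If $\chi\in\Irr(X\mid\lambda)$ has odd degree, then $\chi^0$ is an irreducible Brauer character of $X/R$ of odd degree. It lies in a relevant block, so $\chi^0=\varphi$. Hence the unique block of $X$ over $\lambda$ is EHZD. Since $O_2(H)=1$, we have $X<G$, and this block is nilpotent by minimality. By $(*)$, we get $X=P\times Z$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{A}]
By Theorem \ref{nil}(i), it remains to rule out our minimal counterexample. Lemma \ref{self} gives $\bar P>1$. Fix an involution $z\in Z(\bar P)$ and a relevant block $c$ of $H$.

Suppose that $z\in Q\le\bar P$. Then $C_H(Q)=C_{\bar P}(Q)\times Z$ has a unique block $e_Q$ over $\lambda$. So $(Q,e_Q)$ is a $c$-Brauer pair fixed by $N_H(Q)$. As $c$ is nilpotent, $N_H(Q)/C_H(Q)$ is a $2$-group. Every essential subgroup of $\cF_{\bar P}(H)$ contains $Z(\bar P)$, so there are none. By Alperin's fusion theorem and Frobenius' theorem, $H$ has a normal $2$-complement $K$. Since $C_K(z)=Z$, the involution $z$ inverts $K/Z$, and $K/Z$ is abelian. Also $K>Z$, because $G\ne P\times Z$.

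Now $G/Z$ is solvable with Fitting subgroup $RZ/Z$. Write $\Phi(G/Z)=\Phi Z/Z$ with $\Phi\le R$. By Gasch\"utz's theorem, $R/\Phi$ is elementary abelian, is complemented in $G/\Phi Z$, and is a faithful module for $H/Z$. In particular, every $P$-invariant element of $V=\Irr(R/\Phi)$ extends to $P$, and so belongs to $\Lambda$.

The group $\bar P$ permutes the homogeneous $K$-components $V_1,\dots,V_m$ of $V$. In each $V_i$, the stabiliser of $V_i$ in $\bar P$ fixes a non-zero vector. Hence there is a $\bar P$-fixed vector $v=v_1+\dots+v_m$ with $0\ne v_i\in V_i$. Since $K/Z$ is abelian,
\[K_v=\bigcap_i K_{v_i}=\bigcap_i C_K(V_i)=Z.\]
By \eqref{param}, the index $|H:H_v|=|K:Z|$ divides $d$. On the other hand, a character in $\Irr_0(c)$ has odd degree $d$ and so restricts irreducibly to $K$. As $Z$ is central, $d^2\le|K:Z|$. This contradicts $K>Z$.
\end{proof}

\section{Proof of Theorem \ref{B}}\label{s3}

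We keep the notation of Theorem \ref{B}.

\begin{lem}\label{easy}
Theorem \ref{B} holds if $\bar b$ is nilpotent or principal.
\end{lem}

\begin{proof}
If $\bar b$ is nilpotent, then so is $b$. Nilpotent $2$-blocks of quasi-simple groups have abelian defect groups \cite{AE}, so (i) holds with $\tilde L=L$.

Suppose that $\bar b$ is principal, so that $\bar L=S$. The block has even dimension, and hence has an even number of odd degree characters. A Sylow $2$-subgroup of $\Aut(S)$ fixes $\vartheta_1=1_S$, so it fixes another one, say $\vartheta_2$. Both are stable by Lemma \ref{stable}(iii). Every non-trivial character degree of $S$ exceeds $|\Out(S)|_{2'}$. This is clear when $\Out(S)$ is a $2$-group, and otherwise follows from the bounds in \cite{LS}. So (ii) holds.
\end{proof}

From now on, $\bar b$ is neither nilpotent nor principal. We regard $\fA_5$, $\fA_6$ and $G_2(2)'$ as groups of Lie type in odd characteristic, and ${}^2G_2(3)'$ as $\SL_2(8)$. The Tits group does not occur, since its non-principal blocks have defect zero.

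\begin{pro}\label{small}
Theorem \ref{B} holds if $\bar L=\fA_n$ with $n\ge7$, if $S$ is sporadic, or if $\bar L$ is one of $3.\fA_6$, $3.\fA_7$, $3.G_2(3)$, $3.\Omega_7(3)$, $3_1.U_4(3)$ and $3_2.U_4(3)$.
\end{pro}

\begin{proof}
Here $\Out(S)$ is a $2$-group. Height zero degrees have equal $2$-parts, so (ii) follows once we find two stable characters of different degrees.

Let $\bar L=\fA_n$. Then $\bar b$ is the only block of $\fA_n$ covered by a block of $\fS_n$ with weight $w\ge2$ and core $\kappa=(j,j-1,\dots,1)$, say. Consider the partition obtained by adding $2w$ to the first part of $\kappa$. Its $2$-quotient consists of $(w)$ and the empty partition. Consider also the partition obtained by replacing $(w)$ with $(1^w)$ in this quotient. By the relative hook formula \cite[Theorem 9.1]{MN}, the two degrees are
\[\frac{n!\,\chi_\kappa(1)}{|\kappa|!\;2^w\,w!\,\prod_{i=0}^{w-1}|2j+1\pm2i|},\]
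with the signs $+$ and $-$ respectively. They differ because $w\ge2$. Both characters have height zero, since the defect groups have order $(2^ww!)_2$. By Theorem \ref{murai}, their restrictions to $\fA_n$ are irreducible of height zero, and so are stable.

In the remaining cases, \cite[Theorem 6.1]{MN} shows that the non-nilpotent block $\bar b$ is not EHZD. If no outer automorphism fixes $\bar b$, then all its height zero characters are stable and we are done. This covers all the triple covers except $3.\fA_6$ and $3_i.U_4(3)$, since their outer automorphisms invert the centre.

For $3.\fA_6$ and $3_i.U_4(3)$, we read from \cite{Atlas} that there is a unique block of positive defect over each faithful central character. It contains unique characters of degrees $9$ and $15$ in the first case, and of degrees $729$ and $945$ in the second. These are stable by Lemma \ref{stable}(iii).

Finally, let $\bar L=S$ be sporadic, with an outer automorphism $\sigma$ fixing $\bar b$. Then $|\Out(S)|=2$, so the stable characters are the $\sigma$-fixed members of $\Irr_0(\bar b)$. By \cite{La}, the defect groups are Klein four, dihedral of order $8$ or semidihedral of order $16$. We use the following facts from \cite{Bra,Ol}. There are four characters of height zero. For each subsection $(x,b_x)$ with $x$ of maximal order, $b_x$ has a unique irreducible Brauer character. The average $\delta(\chi)$ of the generalised decomposition numbers $d^x_\chi$ over these subsections is $\pm1$ if $\chi$ has height zero, and is $0$ otherwise.

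The function $\delta$ is $\sigma$-invariant, and the orthogonality relations give $\sum_\chi\delta(\chi)\chi(1)=0$. By Theorem \ref{murai}, $\sigma$ fixes a height zero character, so it fixes two or four. Suppose that the fixed ones have a common degree $a$. Since $\bar b$ is not EHZD, $\sigma$ must interchange two characters of a degree $a'\neq a$. The relation then reads $(\pm1\pm1)a=\pm2a'$, which is impossible.
\end{proof}

In all other cases, $\bar L$ is a quotient of $G=\bG^F$, where $\bG$ is simple and simply connected in characteristic $r$. We also write $b$ for the corresponding block of $G$. The non-principal blocks of Suzuki groups and of ${}^2F_4(q)$ have defect zero \cite{Hu}, and those of ${}^2G_2(q)$ have a single degree \cite{Wa}. So we may assume that $F$ is a Frobenius map defining an $\mathbb F_q$-structure, with $q=r^f$.

Let $\tilde G=\tilde\bG^F$ come from a regular embedding. Let $\bG^*$ be the dual group, and put $G^*=\bG^{*F}$. For semisimple $s\in G^*$, put $A(s)=C_{\bG^*}(s)/C^\circ_{\bG^*}(s)$, and let $\nu(s)$ be the number of positive roots of $C^\circ_{\bG^*}(s)$. We use the following standard facts \cite{CE,GM}.
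\begin{itemize}
\item The order of $A(s)$ divides $|Z(\bG)|$, and its exponent divides the order of $s$. The length of each $\tilde G$-orbit in the Lusztig series $\cE(G,s)$ divides $|A(s)^F|$.
\item The semisimple characters in $\cE(G,s)$ form one $\tilde G$-orbit, of length $|A(s)^F|$. Their degree is $|G^*:C_{G^*}(s)|_{r'}$, and it divides all degrees in $\cE(G,s)$. The regular characters form an orbit of the same length, and their degree is $q^{\nu(s)}$ times as large.
\item The central character of $\cE(G,s)$ is the image of $s$ in $G^*/[G^*,G^*]\cong\Irr(Z(G))$.
\item Automorphisms of $G$ permute the Lusztig series, the semisimple characters and the regular characters, compatibly with bijective endomorphisms of $\bG^*$.
\end{itemize}

\begin{pro}\label{even}
Theorem \ref{B} holds if $r=2$.
\end{pro}

\begin{proof}
By \cite{Hu}, $b$ consists of all characters of positive defect over some $1\ne\lambda\in\Irr(Z(G))$. So $G$ is $\SL_n^\epsilon(q)$ with $n=3$ or $n\ge5$, or is of type $E_6^\epsilon(q)$. Here $\epsilon=-1$ for the twisted groups and $\epsilon=1$ otherwise. Semisimple characters have odd degree. By Lemma \ref{stable}(iii), an $\Aut(G)_b$-invariant set of semisimple characters in $b$ contains a stable character if its size is odd.

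Let $\bM$ be an $F$-stable Levi subgroup of $\bG^*$ of type $A_{n-2}$ or (for $n\ge5$) $A_1A_{n-3}$ in the first case, and of type $D_5$ or $A_1A_4$ in the second. Each such $\bM$ is self-normalising. Its centre is the image of a fundamental coweight that takes values in $\{0,\pm1,\pm2\}$ on the roots. The group $Z(\bM)^F$ is cyclic of odd order $q-\epsilon$ and maps onto $\Irr(Z(G))$. Its non-trivial elements have centraliser $\bM$ and are pairwise non-conjugate.

So the semisimple characters over $\lambda$ whose labels have centraliser conjugate to $\bM$ form an invariant set of odd size $(q-\epsilon)/|Z(G)|$. Thus $b$ has a stable character of degree $|G^*:\bM^F|_{2'}$.

Except when $n=3$, the two choices of $\bM$ give stable characters $\vartheta_1,\vartheta_2$ whose degrees have ratio
\[\frac{q^{n-1}-\epsilon^{n-1}}{q^2-1}\qquad\text{or}\qquad\frac{(q^3+\epsilon)(q^8-1)}{q^2-1}.\]
In both cases the ratio exceeds $q^2\ge f(q+1)\ge|\Out(S)|_{2'}$. So (ii) holds.

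Let $n=3$. Then $3$ divides $q-\epsilon$, and $q\ge4$. We have a stable character $\vartheta_2$ of degree $q^2+\epsilon q+1$. The maximal torus of $G^*$ of this order maps onto $\Irr(Z(G))$, and its non-trivial elements are regular. Those mapping to $\lambda$ lie in an odd number of classes, and each class labels one or three semisimple characters. This gives a stable character $\vartheta_1$ of degree dividing $(q-\epsilon)(q^2-1)$. The integer $(q^2+\epsilon q+1)/3$ is prime to $6(q^2-1)$ and is larger than $f$. So it does not divide $\vartheta_1(1)|\Out(S)|$, where $|\Out(S)|=6f$. Again (ii) holds.
\end{proof}

Now let $r$ be odd. The exceptional multipliers in odd characteristic are $3$-groups, so $L$ is also a quotient of $G$. By the theorem of Brou\'e and Michel, $b$ is contained in
\[\cE_2(G,s)=\bigcup_t\cE(G,st)\]
for some semisimple $s$ of odd order, unique up to conjugacy, where $t$ runs over the $2$-elements of $C_{G^*}(s)$. The characters in $\cE(G,s)$ are trivial on $O_2(Z(G))$.

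\begin{lem}\label{extend}
If $\vartheta\in\cE(G,s)\cap\Irr_0(b)$ is fixed by a Sylow $2$-subgroup of $\Aut(G)_b$, then $\vartheta$ is a stable character of $\bar b$.
\end{lem}

\begin{proof}
We must extend $\vartheta$ to $\bar L\cdot T$ for a Sylow $2$-subgroup $T$ of $\Aut(G)_\vartheta$. For this we may replace $\vartheta$ by a $\tilde G$-conjugate. Let $E$ be the group of field and graph automorphisms. By \cite[Theorem 2.18]{CS}, we may assume that $(\tilde G\rtimes E)_\vartheta=\tilde G_\vartheta\rtimes E_\vartheta$ and that $\vartheta$ extends to $G\rtimes E_\vartheta$. Let $G_1/G$ and $E_1$ be Sylow $2$-subgroups of $\tilde G/G$ and $E_\vartheta$. Since $|A(s)|$ is odd, $G_1$ fixes $\vartheta$.

Choose $\tilde\vartheta\in\cE(\tilde G,\tilde s)$ over $\vartheta$, with $\tilde s$ of odd order. Restriction from $\tilde G$ to $G$ is multiplicity-free, so $\tilde\vartheta_{G_1}$ has a unique constituent $\vartheta_1$ over $\vartheta$, and $\vartheta_1$ extends $\vartheta$. Any other choice of $\tilde\vartheta$ differs by a linear character of $\tilde G/G$ of odd order, and gives the same $\vartheta_1$. Hence $\vartheta_1$ is $E_1$-invariant. It is also trivial on $O_2(Z(\tilde G))$.

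Restriction is a bijection from $\Irr(G_1E_1\mid\vartheta_1)$ to $\Irr(GE_1\mid\vartheta)$ \cite[Lemma 6.8]{N18}. So $\vartheta_1$ extends to $G_1E_1$. Factor out $O_2(Z(\tilde G))$ and the kernel of $G\to\bar L$. By Lemma \ref{stable}(i), the quotient is $\bar L\cdot T$.
\end{proof}

\begin{pro}\label{odd}
Theorem \ref{B} holds if $r$ is odd.
\end{pro}

\begin{proof}
Put $\bC=C^\circ_{\bG^*}(s)$. If $\bC$ is a torus, then all characters in $\cE_2(\tilde G,\tilde s)$ have the same degree, for any preimage $\tilde s$ of $s$ of odd order. Then (i) holds with $\tilde L$ the quotient of $\tilde G$ by the kernel of $G\to L$. So assume that $\nu(s)\ge1$.

\emph{Case 1: $b$ contains a semisimple and a regular character of $\cE(G,s)$.} The degree of a semisimple character of $\cE(G,s)$ divides every degree in $\cE_2(G,s)$, because $C_{G^*}(st)\le C_{G^*}(s)$. So both kinds of characters have height zero. The semisimple characters in $b\cap\cE(G,s)$ form an $\Aut(G)_b$-invariant set. Its size divides $|A(s)^F|$ and so is odd. The same holds for the regular ones. By Lemma \ref{extend}, there are stable characters $\vartheta_1,\vartheta_2$ with $\vartheta_2(1)=q^{\nu(s)}\vartheta_1(1)$.

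It suffices to show that $q^{\nu(s)}>|\Out(S)|_r$. We have $|\Out(S)|_r=f_r<q$, unless $r=3$ and $S$ is $D_4(q)$ or ${}^3D_4(q)$. For these groups $|\Out(S)|_3=3f_3$, which is less than $q$ unless $q=3$.

For $q=3$, we claim that $\nu(s)\ge2$. Otherwise $\bC$ is a Levi subgroup of type $A_1$, and $s\in Z(\bC)^F$. For $D_4(3)$, the order of $Z(\bC)^F$ is a product of three factors $3\pm1$, so $s=1$, which is absurd. For ${}^3D_4(3)$, the group $Z(\bC)^F$ is cyclic of order $3^3\pm1$, and its elements of order $7$ or $13$ have centralisers of type $A_2$ \cite{DM}. This proves the claim, and (ii) holds.

\emph{Case 2: all other blocks.} By \cite[Theorem A]{KM15}, after conjugating $s$, there are an $F$-stable Levi subgroup $\bJ$ of $\bG$ and $\zeta\in\cE(\bJ^F,s)$ with two properties. First, all constituents of $R_\bJ^\bG(\zeta)$ lie in $b$. Second, if $\bM=C^\circ_{\bJ^*}(s)$, then the unipotent characters of $\bM^F$ corresponding to $\zeta$ lie over characters of $[\bM,\bM]^F$ of central defect.

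Suppose that $\bM$ is a torus, and let $(\bT,\hat s)$ be dual to $(\bM,s)$. The constituents of $R_\bT^\bJ(\hat s)$ are the conjugates of $\zeta$ under diagonal automorphisms. By transitivity, all constituents of $R_\bT^\bG(\hat s)$ lie in $\tilde G$-conjugates of $b$. But $R_\bT^\bG(\hat s)$ involves every semisimple and every regular character of $\cE(G,s)$. This puts us in Case 1.

So $\bM$ is not a torus. Groups of types $A$, $B$, $C$, $D$ in odd characteristic have no unipotent characters of central $2$-defect \cite[Theorem 21.14]{CE}, \cite{DM}. Hence $\bM$ has a component of exceptional type. If $\bG$ has type $G_2$, $F_4$ or $E_6$, then $\bM=\bG^*$ and $b$ has defect zero, contrary to our assumption.

Thus $\bG$ has type $E_7$ or $E_8$, and $C_{\bG^*}(s)=\bC$. Since $s$ has odd order, $[\bC,\bC]$ has type $E_6$, $E_6A_1$, $E_6A_2$, $E_7$ or $E_8$, possibly twisted.

Except in type $E_6A_2$, the group $\bC$ is a Levi subgroup. Let $\bK\le\bG$ be dual to it. Lusztig induction, twisted by $\hat s$, gives a bijection $\cE_2(\bK^F,1)\to\cE_2(G,s)$ that preserves blocks and multiplies all degrees by one constant \cite{BR}. The principal block of $\bK^F$ contains the trivial and Steinberg characters, and so leads to Case 1. The other unipotent blocks and their defect groups are determined in \cite{En}. For type $E_6A_2$, the blocks and their defect groups are given by \cite[Theorem 1.2]{KM13} and the table for $E_8$ at the prime $2$ in that paper.

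We quote the outcome. Let $\mu$ denote one of the two cuspidal unipotent characters $E_6[\omega^{\pm1}]$ of $E_6(q)$, or their analogues for ${}^2E_6(q)$, where $\omega$ is a primitive cube root of unity. These have $2$-defect zero. If $[\bC,\bC]$ has type $E_6$, then the unipotent block of $\bK^F$ has central defect groups. So $b$ has a single degree, contrary to our assumption. In the other types, a block $b$ outside Case 1 with non-trivial defect group $D$ contains two characters of $\cE(G,s)$ with the following Jordan labels.
\[\begin{array}{c|c|c|c}
[\bC,\bC]&\text{labels}&\text{ratio of degrees}&|D|/|Z^\circ(\bC)^F|_2\\ \hline
E_6A_1&\mu\otimes1,\quad\mu\otimes\mathrm{St}&q&|\SL_2(q)|_2\\
E_6A_2&\mu\otimes1,\quad\mu\otimes\mathrm{St}&q^3&|\SL_3^{\pm}(q)|_2\\
E_7&(\mu,1),\quad(\mu,\varepsilon)&q^9&|\SL_2(q)|_2\\
E_8&(\mu,\phi_{1,0}),\quad(\mu,\phi_{1,6})&q^{30}&|G_2(q)|_2
\end{array}\]
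In the second row, $\SL_3^\pm(q)$ is the rational form of the factor $A_2$. In each row, the degree formulae show that both characters satisfy $|G|_2/\chi(1)_2=|D|$, so they have height zero. Each is the only character of its degree in $b\cap\cE(G,s)$, and hence is fixed by $\Aut(G)_b$. They are stable by Lemma \ref{extend}. The ratio of their degrees is a power of $r$ larger than $f_r=|\Out(S)|_r$, so (ii) holds.
\end{proof}

\begin{proof}[Proof of Theorem \ref{B}]
By the classification of finite simple groups and their Schur multipliers, every case is covered by Lemma \ref{easy} and Propositions \ref{small}, \ref{even} and \ref{odd}.
\end{proof}

\begin{thebibliography}{KM15}
\small
\bibitem[AE]{AE} J. An and C. W. Eaton, Nilpotent blocks of quasisimple groups for the prime two, \emph{Algebr. Represent. Theory} 16 (2013), 1--28.
\bibitem[AKO]{AKO} M. Aschbacher, R. Kessar and B. Oliver, \emph{Fusion Systems in Algebra and Topology}, Cambridge Univ. Press, 2011.
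\bibitem[At]{Atlas} J. H. Conway, R. T. Curtis, S. P. Norton, R. A. Parker and R. A. Wilson, \emph{Atlas of Finite Groups}, Oxford Univ. Press, 1985.
\bibitem[BR]{BR} C. Bonnaf\'e and R. Rouquier, Cat\'egories d\'eriv\'ees et vari\'et\'es de Deligne--Lusztig, \emph{Publ. Math. IH\'ES} 97 (2003), 1--59.
\bibitem[Bra]{Bra} R. Brauer, On $2$-blocks with dihedral defect groups, \emph{Symposia Math.} 13 (1974), 367--393.
\bibitem[BP]{BP} M. Brou\'e and L. Puig, A Frobenius theorem for blocks, \emph{Invent. Math.} 56 (1980), 117--128.
\bibitem[CE]{CE} M. Cabanes and M. Enguehard, \emph{Representation Theory of Finite Reductive Groups}, Cambridge Univ. Press, 2004.
\bibitem[CS]{CS} M. Cabanes and B. Sp\"ath, The McKay Conjecture on character degrees, \emph{Ann. of Math.} (2026).
\bibitem[DM]{DM} D. I. Deriziotis and G. O. Michler, Character table and blocks of finite simple triality groups ${}^3D_4(q)$, \emph{Trans. Amer. Math. Soc.} 303 (1987), 39--70.
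\bibitem[En]{En} M. Enguehard, Sur les $l$-blocs unipotents des groupes r\'eductifs finis quand $l$ est mauvais, \emph{J. Algebra} 230 (2000), 334--377.
\bibitem[GM]{GM} M. Geck and G. Malle, \emph{The Character Theory of Finite Groups of Lie Type}, Cambridge Univ. Press, 2020.
\bibitem[Gr]{Gr} J.-B. Gramain, On a conjecture of G. Malle and G. Navarro on nilpotent blocks, \emph{Electron. J. Combin.} 18 (2011); arXiv:1011.2789.
\bibitem[Hu]{Hu} J. E. Humphreys, Defect groups for finite groups of Lie type, \emph{Math. Z.} 119 (1971), 149--152.
\bibitem[Isa]{Isa} I. M. Isaacs, \emph{Character Theory of Finite Groups}, Academic Press, 1976.
\bibitem[IS]{IS} I. M. Isaacs and S. D. Smith, A note on groups of $p$-length $1$, \emph{J. Algebra} 38 (1976), 531--535.
\bibitem[KLN]{KLN} R. Kessar, M. Linckelmann and G. Navarro, A characterisation of nilpotent blocks, \emph{Proc. Amer. Math. Soc.} 143 (2015), 5129--5138.
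\bibitem[KM13]{KM13} R. Kessar and G. Malle, Quasi-isolated blocks and Brauer's height zero conjecture, \emph{Ann. of Math.} 178 (2013), 321--384.
\bibitem[KM15]{KM15} R. Kessar and G. Malle, Lusztig induction and $\ell$-blocks of finite reductive groups, \emph{Pacific J. Math.} 279 (2015), 269--298.
\bibitem[KP]{KP} B. K\"ulshammer and L. Puig, Extensions of nilpotent blocks, \emph{Invent. Math.} 102 (1990), 17--71.
\bibitem[LS]{LS} V. Landazuri and G. M. Seitz, On the minimal degrees of projective representations of the finite Chevalley groups, \emph{J. Algebra} 32 (1974), 418--443.
\bibitem[La]{La} P. Landrock, The non-principal $2$-blocks of sporadic simple groups, \emph{Comm. Algebra} 6 (1978), 1865--1891.
\bibitem[MN]{MN} G. Malle and G. Navarro, Blocks with equal height zero degrees, \emph{Trans. Amer. Math. Soc.} 363 (2011), 6647--6669.
\bibitem[MR]{MR} J. M. Mart\'inez and D. Rossi, Degree divisibility in Alperin--McKay correspondences, arXiv preprint, April 2022.
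\bibitem[Mu]{Mu} M. Murai, Block induction, normal subgroups and characters of height zero, \emph{Osaka J. Math.} 31 (1994), 9--25.
\bibitem[N98]{N98} G. Navarro, \emph{Characters and Blocks of Finite Groups}, Cambridge Univ. Press, 1998.
\bibitem[N18]{N18} G. Navarro, \emph{Character Theory and the McKay Conjecture}, Cambridge Univ. Press, 2018.
\bibitem[NS]{NS} G. Navarro and B. Sp\"ath, On Brauer's height zero conjecture, \emph{J. Eur. Math. Soc.} 16 (2014), 695--747.
\bibitem[OT]{OT} T. Okuyama and Y. Tsushima, Local properties of $p$-block algebras of finite groups, \emph{Osaka J. Math.} 20 (1983), 33--41.
\bibitem[Ol]{Ol} J. B. Olsson, On $2$-blocks with quaternion and quasidihedral defect groups, \emph{J. Algebra} 36 (1975), 212--241.
\bibitem[Pu]{Pu} L. Puig, \emph{On the Local Structure of Morita and Rickard Equivalences between Brauer Blocks}, Birkh\"auser, 1999.
\bibitem[PZ]{PZ} L. Puig and Y. Zhou, Glauberman correspondents and extensions of nilpotent block algebras, \emph{J. London Math. Soc.} 85 (2012), 809--837.
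\bibitem[Ru]{Ru} L. Ruhstorfer, The Alperin--McKay and Brauer's height zero conjecture for the prime $2$, \emph{Ann. of Math.} 201 (2025), 379--457.
\bibitem[Sp]{Sp18} B. Sp\"ath, Reduction theorems for some global-local conjectures, in \emph{Local Representation Theory and Simple Groups}, Eur. Math. Soc., 2018, 23--61.
\bibitem[Wa]{Wa} H. N. Ward, On Ree's series of simple groups, \emph{Trans. Amer. Math. Soc.} 121 (1966), 62--89.
\end{thebibliography}

\end{document}
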